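\documentclass[11pt]{article}
\usepackage{amsthm,amssymb,amsmath}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}
\setenumerate{label=(\alph*),leftmargin=*}
\newcommand{\reg}{{\sf Reg}}
\newcommand{\diff}{{\sf Diff}}
\newcommand{\N}{\mathbb N}
\newcommand{\sN}{{}^*\mathbb N}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\x}{{\bf x}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dn}{{\downarrow}}
\newcommand{\br}[1]{\langle #1\rangle}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\begin{document}
\title{Difference hierarchies and random words\\
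with an application to Straubing's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Straubing conjectured that a regular language defined by a first-order
sentence with arbitrary numerical predicates can be defined with regular
numerical predicates and no additional quantifier alternation. This was
known for the first level of the alternation hierarchy and for parts of
the second. We prove it for every level: for all $k\ge1$, the regular
languages of $\Sigma_k[\cN]$, $\Pi_k[\cN]$ and $\cB\Pi_k[\cN]$ are exactly
the languages of $\Sigma_k[\reg]$, $\Pi_k[\reg]$ and $\cB\Pi_k[\reg]$. No
neutral letter is assumed. The result holds at each level of the difference
hierarchies over $\Sigma_k$ and $\Pi_k$, it holds for separation as well as
for definability, and it comes with an exponential circuit lower bound. The
proof turns chains of words witnessing that regular predicates do not
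suffice into chains of probability distributions witnessing that small
circuits do not suffice.
\end{abstract}

\section{Introduction}\label{sec:intro}

Barrington, Compton, Straubing and Th\'erien~\cite{BCST} showed that a
regular language which is first-order definable with arbitrary numerical
predicates is also first-order definable with regular ones. Their argument
gives no control over the quantifier prefix. Straubing's central
conjecture~\cite{Straubing94}, applied to the alternation hierarchy, asserts
that the number of alternations can be preserved. Writing $\cN$ for the class
of all numerical predicates, the statements in question are
\begin{equation}\label{eq:conj}
  \Sigma_k[\cN]\cap\reg=\Sigma_k[\reg]
  \qquad\text{and}\qquad
  \cB\Pi_k[\cN]\cap\reg=\cB\Pi_k[\reg].
\end{equation}

For $k=1$, the first equality may be found in~\cite{Straubing94} and the
second is due to Maciel, P\'eladeau and Th\'erien~\cite{MPT}. Borlido,
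Gehrke, Krebs and Straubing~\cite{BGKS} derived the second one from a theorem
on difference chains (see also~\cite{KS}) and recorded the case $k>1$ as
open. The closest later work is that of Barloy, Cadilhac, Paperman and
Zeume~\cite{BCPZ}. They settled the case of $\Sigma_2$ for languages with a
neutral letter, and the case of $\Sigma_2\cap\Pi_2$ in general.

We prove both equalities in~\eqref{eq:conj} for every $k$
(Corollary~\ref{cor:final}). They follow from a more precise statement,
Theorem~\ref{thm:gap}. Suppose that two disjoint regular languages cannot be
separated by a difference chain of $m$ languages from $\Sigma_k[\reg]$. Then,
for some $\delta>0$ and infinitely many lengths $N$, they cannot be separated
by a difference chain of $m$ circuits of the corresponding shape, even when
gates have fan-in $2^{N^\delta}$ and each input gate computes an arbitrary
function of $N^\delta$ letters. The same holds for $\Pi_k$. Straubing's
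conjecture also has a version with modular quantifiers, which we do not
address.

The proof has two parts. In Section~\ref{sec:random} we compare random words
according to the probability with which $\Sigma_k$ circuits accept them. We
show that these comparisons obey a probabilistic form of the rule
\begin{equation}\label{eq:rule}
  y\le_{k-1}x\quad\Longrightarrow\quad x^\omega\le_k x^\omega y\,x^\omega .
\end{equation}
This rule comes from the theory of polynomial closure, developed by Pin and
Weil~\cite{PW} and by Place and Zeitoun~\cite{PZ}; see also~\cite{AKK}. The
only fact we need from circuit complexity is that bounded-depth circuits have
small average sensitivity~\cite{LMN,Boppana}.

In Section~\ref{sec:robust} we show that this rule, together with
concatenation, accounts for every failure of separation by regular
predicates. We record sets of semigroup elements and enlarge the idempotent
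ones, as in the separation algorithms of Place and Zeitoun~\cite{PZ} and
Place~\cite{Place} for low levels, and we decompose words in the manner of
Simon's factorization forests~\cite{Simon}. The difficulty at higher levels
is that the word $x$ in~\eqref{eq:rule} must satisfy several requirements at
once, and meeting one of them creates others. We control this recursion by
adapting Tait's computability method~\cite{Tait} from the typed
$\lambda$-calculus; a recursion of the same shape occurs in game
semantics~\cite{Clairambault}. A recent preprint~\cite{DotDepth} announces
that all levels of the dot-depth hierarchy are decidable. We use nothing from
it, and we have not compared its method with that of
Section~\ref{sec:robust}.

The two parts are combined in Section~\ref{sec:application}.
Sections~\ref{sec:prel1} and~\ref{sec:prel2} supply the background for the
sections that follow them.

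\section{Preliminaries on logic on words and circuits}\label{sec:prel1}

\paragraph{The alternation hierarchy}
We fix a finite alphabet $A$. Only non-empty words are regarded as
structures, so a \emph{language} is a subset of $A^+$. A $d$-ary
\emph{numerical predicate} $R$ assigns to each length $N$ a set
$R(N)\subseteq\{1,\dots,N\}^d$. It is \emph{regular} if a finite automaton,
reading a word of length $N$ with the positions $\x$ marked, can decide
whether $\x\in R(N)$. Following~\cite{BGKS}, we write $\reg$ both for the
regular predicates and for the regular languages.

Formulas are built from letter predicates $a(x)$ and numerical predicates.
For $k\ge1$ and $\cR\in\{\cN,\reg\}$, the class $\Sigma_k[\cR]$ consists of
the languages defined by prenex sentences with predicates from $\cR$ and $k$
alternating blocks of quantifiers, the first being existential. Their
complements form $\Pi_k[\cR]$. Both classes are bounded lattices, and each
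generates the Boolean algebra $\cB\Pi_k[\cR]$. When $\cR=\reg$, all these
languages are regular~\cite{Straubing94}. We let $\Sigma_0[\reg]=\Pi_0[\reg]$
consist of the regular languages in which membership depends only on length.

For $k\ge1$, the lattice $\Sigma_k[\reg]$ contains $\Pi_{k-1}[\reg]$ and the
languages $\{a\}$ with $a\in A$. It is also closed under concatenation. To
see this, quantify existentially over the last position $z<N$ of the first
factor, and relativize the two sentences to the positions $\le z$ and $>z$.
A predicate $R(\x)$ becomes $\x\in R(z)$ in the first sentence and
$\x-z\in R(N-z)$ in the second, and these are regular predicates of $(\x,z)$.

\paragraph{Finite sublattices and their preorders}
A finite bounded lattice $D$ of languages determines a preorder on $A^+$, in
which $u\le v$ when every member of $D$ containing $u$ contains $v$. The
upsets of this preorder are exactly the members of $D$.

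We define finite bounded sublattices $D_k^r$ of $\Sigma_k[\reg]$ for
$k,r\ge0$. Let $D_0^r$ be the Boolean algebra generated by the conditions
$|w|=\ell$ and $|w|\equiv i\pmod\ell$ with $1\le\ell\le r$. For $k\ge1$, let
$D_k^0$ be generated by the languages $\{a\}$. Let $D_k^{r+1}$ be generated by
the members of $D_k^r$, the concatenations of two members of $D_k^r$, and the
complements of the members of $D_{k-1}^r$. We write $\le_k^r$ for the
preorder of $D_k^r$. It becomes finer as $r$ grows, and for $k\ge1$ we have:
\begin{enumerate}[label=(O.\arabic*)]
\item\label{O1} if $a\in A$ and $a\le_k^0v$, then $v=a$;
\item\label{O2} if $u_1u_2\le_k^{r+1}v$, then $v=v_1v_2$ with
  $u_1\le_k^rv_1$ and $u_2\le_k^rv_2$;
\item\label{O3} if $u\le_k^{r+1}v$, then $v\le_{k-1}^ru$.
\end{enumerate}
For~\ref{O2}, use the concatenation of the $\le_k^r$-upsets generated by
$u_1$ and $u_2$. The other two are immediate.

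\paragraph{Difference chains}
For a family $D$ of subsets of a set $K_0$, let $\diff_m(D)$ consist of the
sets
\[
  K=K_1-(K_2-(\cdots-K_m)\cdots),\qquad
  K_1\supseteq\dots\supseteq K_m\ \text{ in }D .
\]
With $K_{m+1}=\emptyset$, an element of $K_i-K_{i+1}$ lies in $K$ exactly when
$i$ is odd. If $D$ is a bounded lattice, then $\bigcup_m\diff_m(D)$ is the
Boolean algebra it generates; see~\cite[Section~3]{BGKS}. We say that $K$
\emph{separates} $L_1$ from $L_0$ if $L_1\subseteq K$ and
$K\cap L_0=\emptyset$. The next lemma adapts the canonical chains
of~\cite{BGKS} to separation.

\begin{lemma}\label{lem:chain}
Let $D$ be a finite bounded lattice of languages with preorder $\le$. If no
member of $\diff_m(D)$ separates $L_1$ from $L_0$, then there are words
$u_1\le\dots\le u_{m+1}$ with $u_i\in L_{i\bmod2}$.
\end{lemma}

\begin{proof}
Put $K_0=A^+$ and $K_i={\uparrow}(K_{i-1}\cap L_{i\bmod2})$. This is a
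decreasing sequence in $D$, and $K_i-K_{i+1}$ is disjoint from
$L_{(i+1)\bmod2}$. If $K_{m+1}$ were empty, then $K_1,\dots,K_m$ would give a
separator. So we may choose $u_{m+1}\in K_m\cap L_{(m+1)\bmod2}$ and then, for
$i=m,\dots,1$, a word $u_i\le u_{i+1}$ in $K_{i-1}\cap L_{i\bmod2}$.
\end{proof}

\paragraph{Circuits}
We identify a circuit with the subset of $A^N$ that it accepts. For a real
number $t\ge1$, let $\Sigma_0\br t$ consist of the subsets of $A^N$ in which
membership depends on at most $t$ positions. Let $\Pi_k\br t$ consist of the
complements of the sets in $\Sigma_k\br t$, and $\Sigma_{k+1}\br t$ of the
unions of at most $2^t$ sets in $\Pi_k\br t$. These classes grow with $t$,
contain $\Sigma_0\br t$, and are preserved by fixing the letters at some
positions.

A block of $d$ quantifiers is a union or an intersection of $N^d$ sets. A
quantifier-free formula, once its variables are assigned, reads a bounded
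number of positions. Hence
\begin{equation}\label{eq:logic-circuit}
  L\in\Sigma_k[\cN]\quad\Longrightarrow\quad
  L\cap A^N\in\Sigma_k\br{O(\log N)},
\end{equation}
and likewise for $\Pi_k$. We will use the following theorem, which sharpens a
bound of Linial, Mansour and Nisan~\cite{LMN}.

\begin{theorem}[Boppana~\cite{Boppana}]\label{thm:boppana}
Fix $d\ge2$. Let $f\colon\{0,1\}^m\to\{0,1\}$ be computed by a depth-$d$
circuit with at most $s\ge2$ unbounded fan-in {\rm AND} and {\rm OR} gates
over literals. Then
\[
  \sum_{i=1}^m\Pr[f(z)\ne f(z^{\oplus i})]=O\bigl((\log s)^{d-1}\bigr),
\]
where $z$ is uniform, $z^{\oplus i}$ is $z$ with its $i$th bit flipped, and
the implied constant depends only on $d$.
\end{theorem}

\section{Random words and their types}\label{sec:random}

A \emph{random word} $X$ is a sequence of probability distributions $X(n)$,
where $X(n)$ is a distribution on the words of a single length $|X(n)|\ge1$,
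and $|X(n)|$ is bounded by a polynomial in $n$. Conditions on random words
are only ever required for sufficiently large $n$. A sequence of words of
polynomial length is a random word, which we call \emph{deterministic}. A
single word is viewed as a constant sequence. In products and powers of
random words, all factors are sampled independently.

\begin{definition}
We write $X\preceq_0Y$ if $|X(n)|=|Y(n)|$ for large $n$. For $k\ge1$, we
write $X\preceq_kY$ if $X\preceq_0Y$ and there is $\delta>0$, called a
\emph{margin}, such that for large $n$,
\[
  \Pr[X(n)\in C]\le\Pr[Y(n)\in C]+n^{-\delta}
  \qquad\text{for all }C\in\Sigma_k\br{n^\delta}.
\]
\end{definition}

Any positive number below a margin is again a margin, and it follows that
$\preceq_k$ is a preorder. Since $\Pi_{k-1}\br t\subseteq\Sigma_k\br t$,
taking complements gives
\begin{equation}\label{eq:reverse}
  X\preceq_kY\quad\Longrightarrow\quad Y\preceq_{k-1}X .
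\end{equation}

Let $X_1,\dots,X_p$ be a list of random words, possibly with repetitions. An
\emph{$\eps$-mixture} of this list is a random word $Z$ for which $Z(n)$ is
sampled as follows. First a \emph{pattern} $(i_1,\dots,i_m)$ with
$1\le m\le n^\eps$ is drawn from a distribution depending on $n$. Then
independent samples of $X_{i_1}(n),\dots,X_{i_m}(n)$ are concatenated. All
patterns occurring for a given $n$ must give the same total length.

\begin{lemma}\label{lem:hybrid}
Suppose $X_i\preceq_kY_i$ for $i=1,\dots,p$. For small enough $\eps>0$, if $Z$
is an $\eps$-mixture of the $X_i$ and $Z'$ is the mixture of the $Y_i$ with
the same distribution of patterns, then $Z\preceq_kZ'$. In particular,
$\preceq_k$ is compatible with concatenation.
\end{lemma}

\begin{proof}
This is clear for $k=0$. Otherwise let $\delta$ be a common margin and let
$\eps\le\delta/2$. Fix a pattern and replace its factors one at a time.
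Conditioning on the other factors shows that each replacement lowers the
probability of a set in $\Sigma_k\br{n^\delta}$ by at most $n^{-\delta}$. The
total loss is at most $n^{-\delta/2}$, and we average over the patterns.
\end{proof}

The next lemma is the probabilistic form of~\eqref{eq:rule}. Its proof
selects a gate that witnesses acceptance, and shows that the selection hardly
depends on a randomly chosen factor.

\begin{lemma}\label{lem:insert}
Let $k\ge1$ and $Y\preceq_{k-1}X$. Let $m=e\lceil n^\eps\rceil$, where $e\ge1$
is an integer and $\eps>0$. Then
\[
  X^m\preceq_kX^{i-1}\,Y\,X^{m-i},
\]
where $i$ is uniformly distributed in $\{2,\dots,m-1\}$.
\end{lemma}

\begin{proof}
Let $t=n^\eta$, with $\eta>0$ to be chosen. Let $C=C_1\cup\dots\cup C_G$, with
$G\le2^t$ and each $C_g$ in $\Pi_{k-1}\br t$. Put $C_0=\emptyset$. Let $g(w)$
be the least $g$ with $w\in C_g$, or $0$ if there is none. Thus $w\in C$ if
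and only if $w\in C_{g(w)}$. Let $W=W_1\cdots W_m$ be a sample of $X(n)^m$,
independent of $i$, and let $\widetilde W$ be obtained by replacing $W_i$ with
an independent sample of $Y(n)$.

If $k=1$, then $C_{g(W)}$ depends on at most $t$ positions. The $i$th factor
contains one of them with probability at most $t/(m-2)$. Hence
$\Pr[\widetilde W\in C]\ge\Pr[W\in C]-t/(m-2)$, and any $\eta<\eps/2$ is a
margin.

Now let $k\ge2$. Let $W^{(j)}$ be obtained from $W$ by replacing $W_j$ with a
fresh sample of $X(n)$. We claim that, for $t\ge2$ and a constant $\kappa$
depending only on $k$,
\begin{equation}\label{eq:sens}
  \sum_{j=1}^m\Pr[g(W)\ne g(W^{(j)})]\le t^\kappa .
\end{equation}
Draw independent samples $U_j^0,U_j^1$ of $X(n)$ for $j\le m$, and put
$U^z=U_1^{z_1}\cdots U_m^{z_m}$ for $z\in\{0,1\}^m$. For uniform $z$, the pair
$(U^z,U^{z^{\oplus j}})$ is distributed as $(W,W^{(j)})$. Fix the samples. A
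function of at most $t$ positions of $U^z$ is a function of at most $t$ bits
of $z$, so it has a disjunctive normal form with at most $2^t$ terms. For
$h\ge1$, the condition $g(U^z)=h$ says that $U^z$ lies in $C_h$ and in no
earlier set. So each binary digit of $g(U^z)$ is computed from $z$ by a
circuit of depth $O(k)$ and size $2^{O(kt)}$. There are at most $t+1$ digits.
Applying Theorem~\ref{thm:boppana} to each digit and averaging over the
samples proves~\eqref{eq:sens}.

Let $\delta$ be a margin for $Y\preceq_{k-1}X$, and take $\eta<\delta$.
Conditionally on $i$ and $W^{(i)}$, the set
\[
  \{x\mid W_1\cdots W_{i-1}\,x\,W_{i+1}\cdots W_m\in C_{g(W^{(i)})}\}
\]
is a fixed member of $\Pi_{k-1}\br t$, while $W_i$ still has distribution
$X(n)$. Applying $Y\preceq_{k-1}X$ to the complement of this set, we obtain
\begin{align*}
  \Pr[\widetilde W\in C]
  &\ge\Pr[\widetilde W\in C_{g(W^{(i)})}]
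   \ge\Pr[W\in C_{g(W^{(i)})}]-n^{-\delta}\\
  &\ge\Pr[W\in C]-\Pr[g(W)\ne g(W^{(i)})]-n^{-\delta}.
\end{align*}
By~\eqref{eq:sens}, the loss is at most $t^\kappa/(m-2)+n^{-\delta}$. If also
$(\kappa+1)\eta<\eps$, this is at most $n^{-\eta}$ for large $n$.
\end{proof}

\begin{example}
For letters $a$ and $b$ we have $a\preceq_0b$. So $b^n\preceq_1X$, where
$X=b^{i-1}ab^{n-i}$ with $i$ random. A second application gives
$X^n\preceq_2X^{j-1}b^nX^{n-j}$ with $j$ random. Thus no $\Sigma_2[\cN]$
language separates the words made of $n$ blocks of length $n$, each with one
$a$, from those in which a single block has lost its $a$. This is the lower
bound at the heart of~\cite{BCPZ}, where it is proved by the method of
limits of~\cite{HJP}.
\end{example}

We keep track of the properties of random words by means of finite
semigroups. An \emph{ordered semigroup} carries a partial order for which
multiplication is monotone.

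\begin{definition}
A \emph{typing} consists of a finite ordered semigroup $Q$, a homomorphism
$\iota\colon A^+\to Q$, and a relation $X\models q$ between random words and
elements of $Q$, called \emph{types}, such that:
\begin{enumerate}[label=(T.\arabic*)]
\item\label{T1} if $X$ is deterministic and $\iota(X(n))=q$ for large $n$,
  then $X\models q$;
\item\label{T2} if $X_i\models q_i$ for $i=1,\dots,p$, then there is $\eps>0$
  such that $Z\models q$ whenever $Z$ is an $\eps$-mixture of the $X_i$ all
  of whose patterns satisfy $q\le q_{i_1}\cdots q_{i_m}$.
\end{enumerate}
A type $q$ is \emph{realized} if $X\models q$ for some $X$.
\end{definition}

By~\ref{T2}, if $X\models q$ and $q'\le q$ then $X\models q'$, and if
$X\models q$ and $Y\models q'$ then $XY\models qq'$. So the realized types are
closed downwards and under products.

Every homomorphism $\gamma\colon A^+\to Q$ to a finite semigroup gives a
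typing: order $Q$ by equality, take $\iota=\gamma$, and let $X\models q$ mean
that $X(n)$ is supported in $\gamma^{-1}(q)$ for large $n$. The product of two
typings is a typing, where $X\models(q,q')$ means $X\models q$ and
$X\models q'$.

For a third construction, let $Q$ be a typing and $k\ge1$. Let $\cD_kQ$ be
the set of downsets of $Q$, including the empty one, ordered by inclusion and
with the product $SS'=\dn\{ss'\mid s\in S,\ s'\in S'\}$. We equip it with the
homomorphism $w\mapsto\dn\iota(w)$ and the relation
\[
  X\models S\quad\iff\quad
  \text{for each $s\in S$ there is $Y$ with $X\preceq_kY$ and $Y\models s$.}
\]

\begin{lemma}
$\cD_kQ$ is a typing.
\end{lemma}

\begin{proof}
For~\ref{T1}, take $Y=X$. For~\ref{T2}, suppose $X_i\models S_i$, and for
$s\in S_i$ choose $Y_{i,s}\models s$ with $X_i\preceq_kY_{i,s}$. Take $\eps$
small enough for Lemma~\ref{lem:hybrid} to apply to these pairs, and
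for~\ref{T2} to apply in $Q$ to the $Y_{i,s}$. Let $Z$ be an $\eps$-mixture
whose patterns satisfy $S\subseteq S_{i_1}\cdots S_{i_m}$, and let $s\in S$.
For each pattern choose $s_l\in S_{i_l}$ with $s\le s_1\cdots s_m$, and replace
the $l$th factor by $Y_{i_l,s_l}$. The resulting mixture $Z'$ satisfies
$Z\preceq_kZ'$ and $Z'\models s$.
\end{proof}

\begin{proposition}\label{prop:power}
Let $E,F\in\cD_kQ$ with $E$ idempotent, and let $X\models E$. Suppose that for
each $s\in F$ there is $Y\models s$ with $Y\preceq_{k-1}X$. Then, for every
integer $e\ge1$ and every small enough $\eps>0$,
\[
  X^m\models E\cup EFE,\qquad\text{where }m=e\lceil n^\eps\rceil .
\]
\end{proposition}

\begin{proof}
For small $\eps$ we have $X^m\models E$ by~\ref{T2}. For each $q\in E$ fix
$Y_q\models q$ with $X\preceq_kY_q$. Consider one of the finitely many types
$q'sq''$ with $q',q''\in E$ and $s\in F$, and take $Y\models s$ with
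$Y\preceq_{k-1}X$. For $2\le i\le m-1$ we have $E=E^{i-1}=E^{m-i}$. So there
are elements $q_l\in E$, depending on $i$ and $m$, with
$q'\le q_1\cdots q_{i-1}$ and $q''\le q_{i+1}\cdots q_m$. With $i$ uniform and
$\eps$ small, Lemmas~\ref{lem:insert} and~\ref{lem:hybrid} give
\[
  X^m\ \preceq_k\ X^{i-1}YX^{m-i}\ \preceq_k\
  Y_{q_1}\cdots Y_{q_{i-1}}\,Y\,Y_{q_{i+1}}\cdots Y_{q_m}.
\]
By~\ref{T2}, the last random word has type $q'sq''$, and hence every smaller
type.
\end{proof}

\section{Preliminaries on finite semigroups and ultrapowers}\label{sec:prel2}

\paragraph{Smooth sequences}
Let $Q$ be a finite semigroup, and let $Q^1$ be $Q$ with an identity
adjoined. The \emph{depth} $d(s)$ of $s\in Q$ is the number of $s'\in Q$ with
$Q^1sQ^1\subsetneq Q^1s'Q^1$. Thus $0\le d(s)<|Q|$, and a product is at least
as deep as each of its factors. If $d(ss')=d(s)$, then $s$ and $ss'$ generate
the same ideal. The stability of finite semigroups~\cite{Pin} then gives
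$s\in ss'Q^1$. Symmetrically, $d(s's)=d(s)$ implies $s\in Q^1s's$.

A sequence $s_1,\dots,s_m$ is \emph{smooth} if each term has the same depth
as the product $s_1\cdots s_m$. Any run of consecutive terms of a smooth
sequence is smooth.

\begin{lemma}\label{lem:smooth}
Let $s_1,\dots,s_m$ be smooth with product $s$.
\begin{enumerate}
\item\label{sm:a} If $s$ is idempotent, then $ss_1=s_1$ and $s_ms=s_m$.
\item\label{sm:b} If $d(ss')>d(s)$, then $d(s_ms')>d(s)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part~\ref{sm:a} follows from $s_1\in sQ^1$ and $s_m\in Q^1s$. For~\ref{sm:b},
suppose instead that $d(s_ms')=d(s_m)$. Then $s_m\in s_ms'Q^1$, so
$s\in ss'Q^1$ and $d(s)\ge d(ss')$.
\end{proof}

\paragraph{Repetitive intervals}
Intervals are always non-empty, and we write $IJ$ for the union of two
intervals when $J$ starts immediately after $I$. Suppose that the intervals
of a finite chain are coloured, and let $e\ge2$. An interval $V$ is
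\emph{$e$-repetitive} if $V=V_1\cdots V_e$, where each $V_l$ has the same
colour as $V$.

\begin{lemma}\label{lem:ramsey}
Every interval is a product of at most $b$ intervals, each a singleton or
$e$-repetitive, where $b$ depends only on $e$ and the number of colours.
\end{lemma}

\begin{proof}
Take such a factorization with as few factors as possible. Colour each pair
of its cut points by the colour of the interval between them. If there are
enough cut points, Ramsey's theorem gives $e+1$ of them with all pairs of one
colour. The factors between the first and the last of these can be merged
into one $e$-repetitive interval, contradicting minimality.
\end{proof}

\paragraph{Ultrapowers}
We fix a non-principal ultrafilter on $\N$ and use the usual vocabulary of
nonstandard analysis~\cite{Goldblatt}. An \emph{internal} object is a sequence
of ordinary objects modulo the ultrafilter. The internal natural numbers form
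$\sN$. Those in $\N$ are \emph{standard}, and the others are
\emph{infinite}. By {\L}o\'s's theorem, statements about finite objects, such
as \ref{O1}--\ref{O3} and the two lemmas above, transfer to internal objects.
We will use the following facts.
\begin{enumerate}[label=(U.\arabic*)]
\item\label{U1} An internal subset of $\sN$ containing all large standard
  numbers contains an infinite number.
\item\label{U2} An internal subset of $\sN$ containing all infinite numbers
  contains a standard number.
\item\label{U3} An internal sequence of length $m\ge1$, $m\in\sN$, in an
  ordinary finite semigroup has a product. It lies in every subsemigroup
  containing all the terms.
\end{enumerate}

A \emph{pseudofinite word} is an element $u$ of the ultrapower of $A^+$. Its
\emph{intervals} are the sets of positions $[p,q]$ with $1\le p\le q\le|u|$
in $\sN$. We apply homomorphisms to finite semigroups, and the relations
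$\le_k^r$ for $r\in\sN$, to intervals by applying them to the factors that
these intervals carry. We write $I\le_kJ$ if $I\le_k^rJ$ for every standard
$r$.

The levels $k$, the random words and the typings always remain ordinary
objects. In particular, the realized types of a typing form a fixed finite
set, so membership in this set is an internal condition.

\section{Pseudofinite words and robust valuations}\label{sec:robust}

Our aim is to imitate a $\le_k$-chain of pseudofinite words by a
$\preceq_k$-chain of random words (Corollary~\ref{cor:chains}). To do so, we
attach to each interval the type that its imitation should have.

\begin{definition}
A \emph{valuation} of a pseudofinite word $u$ in a typing $Q$ is an internal
map assigning a type $\theta^r(I)\in Q$ to each $r\in\sN$ and each interval
$I$ of $u$, such that:
\begin{enumerate}[label=(V.\arabic*)]
\item\label{V1} $\theta^{r+1}(I)\le\theta^r(I)$;
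\item\label{V2} $\theta^{r+1}(IJ)\le\theta^r(I)\,\theta^r(J)$;
\item\label{V3} $\theta^0(I)\le\iota(a)$ if $I$ is a single position carrying
  the letter $a$.
\end{enumerate}
We write $\theta(I)$ for the value of $\theta^r(I)$ at all large standard
$r$. The valuation is \emph{realizable} if $\theta(I)$ is realized for every
interval $I$.
\end{definition}

We have $\theta^c(I)\le\theta(I)\le\theta^r(I)$ for infinite $c$ and standard
$r$. Moreover,
\begin{equation}\label{eq:submult}
  \theta^{r+m-1}(I_1\cdots I_m)\le\theta^r(I_1)\cdots\theta^r(I_m)
  \qquad\text{and}\qquad\theta(IJ)\le\theta(I)\theta(J).
\end{equation}
If $I$ has standard length and carries the word $w$, then
$\theta(I)\le\iota(w)$, and so $w\models\theta(I)$.

A homomorphism $\gamma$ to a finite semigroup gives a valuation of every
pseudofinite word, namely $\gamma^r(I)=\gamma(I)$. Two valuations of the same
word have a product $\theta\times\theta'$, with values in the product typing.
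Finally, let $\tau$ be a valuation of $v$ in $Q$, let $k\ge1$, and let $u$ be
any pseudofinite word. Then
\[
  (T_k\tau)^r(I)=\dn\{\tau^r(J)\mid J\text{ is an interval of $v$ and }
  I\le_k^rJ\}
\]
defines a valuation $T_k\tau$ of $u$ in $\cD_kQ$. Each axiom follows from the
same axiom for $\tau$, using respectively that $\le_k^{r+1}$ refines
$\le_k^r$, property~\ref{O2}, and property~\ref{O1}.

To realize $T_k\tau$ by Proposition~\ref{prop:power}, we need pairs
$Y\preceq_{k-1}X$ in which $X$ retains all the types obtained so far. This
exchanges the roles of $u$ and $v$ and introduces a new requirement, one
level lower. The next definition, by recursion on $k$, anticipates all such
requirements.

\begin{definition}
Let $k\ge0$. A valuation $\theta$ of $u$ is \emph{$k$-robust} if the
valuation
\[
  \theta\times\gamma\times T_{k_1}\tau_1\times\dots\times T_{k_p}\tau_p
\]
of $u$ is realizable whenever $\gamma$ is a homomorphism to a finite
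semigroup, $p\in\N$, $1\le k_i\le k$, and each $\tau_i$ is a
$(k_i-1)$-robust valuation of some pseudofinite word.
\end{definition}

For $k=0$, this only asks that every $\theta\times\gamma$ be realizable. A
$k$-robust valuation is realizable, and it is $j$-robust for all $j\le k$.

\begin{lemma}\label{lem:pairs}
Let $k\ge0$, and let $\tau$ and $\sigma$ be $k$-robust valuations of $v$ and
$u$ respectively. For every large enough standard $r$, the following holds:
whenever $J$ is an interval of $v$, $I$ is an interval of $u$ and
$J\le_k^rI$, there are random words $Y\preceq_kX$ with $Y\models\tau^r(J)$
and $X\models\sigma^r(I)$.
\end{lemma}

\begin{proof}
Let $G$ be the set of pairs of types $(q,q')$ for which there are
$Y\preceq_kX$ with $Y\models q$ and $X\models q'$. It is a finite downset. It
suffices to prove that
\begin{equation}\label{eq:pairs}
  J\le_kI\quad\Longrightarrow\quad(\tau(J),\sigma(I))\in G .
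\end{equation}
Indeed, the assertion of the lemma is an internal condition on $r$,
and~\eqref{eq:pairs} implies it for every infinite $r$. By~\ref{U2} it then
holds for a standard $r$, and by monotonicity for all larger ones.

Let $k\ge1$. As $\sigma$ is $(k-1)$-robust and $\tau$ is $k$-robust, the
valuation $\tau\times T_k\sigma$ of $v$ is realizable. Let $Y$ realize its
value at $J$. Since $J\le_kI$, we have $\sigma(I)\in(T_k\sigma)(J)$. So there
is $X\models\sigma(I)$ with $Y\preceq_kX$.

Let $k=0$. If one of $J$ and $I$ has standard length, then their lengths are
equal, and we take the words they carry. Otherwise their lengths are infinite
and congruent modulo every standard positive integer. By the pigeonhole
principle, $J$ has prefixes carrying ordinary words $y$ and $yy'$, with
$y,y'\in A^+$ and $\iota(yy')=\iota(y)$ in the typing of $\tau$. Write
$J=J'J''$, where $J'$ carries $y$. Define $x$, $x'$ and $I=I'I''$ in the same
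way for $\sigma$, and put $\ell=|x'|\,|y'|$.

Apply $0$-robustness with $\gamma$ the length modulo $\ell$. This gives
$Y''\models\tau(J'')$ and $X''\models\sigma(I'')$ whose lengths are congruent
to $|J''|$ and $|I''|$ modulo $\ell$. The lengths of $yY''(n)$ and $xX''(n)$
then differ by a multiple of $\ell$. So we can choose $j(n),i(n)\ge0$, one of
them zero, such that
\[
  Y=y(y')^{j(n)}\,Y''\qquad\text{and}\qquad X=x(x')^{i(n)}\,X''
\]
have equal, polynomially bounded lengths. By~\ref{T1}, the deterministic
random word $y(y')^{j(n)}$ has type $\iota(y)\ge\tau(J')$. Hence
$Y\models\tau(J)$ by~\eqref{eq:submult}, and similarly $X\models\sigma(I)$.
\end{proof}

We next approximate a valuation $T=T_k\tau$ of $u$ by valuations that can be
realized in stages. A \emph{ranked partition} $\cP$ is an internal partition
of the positions of $u$ into intervals, called \emph{pieces}, with an internal
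assignment of a \emph{rank} $\nu(P)\in\sN$ to each piece $P$. We put
\[
  T_\cP^r(I)=\prod_PT^{\nu(P)+r}(I\cap P),
\]
where the product runs from left to right over the pieces meeting $I$. This
is a valuation in the same typing as $T$. For~\ref{V2}, apply~\ref{V2} for $T$
to the piece meeting both $I$ and $J$, if there is one, and~\ref{V1} to the
other pieces. The remaining axioms are immediate.

\begin{definition}\label{def:height}
A ranked partition has \emph{height} $0$ if its pieces are single positions.
A ranked partition $\cP$ has height $h+1$, relative to $T$, if there are a
ranked partition $\cP'$ of height $h$, called its \emph{predecessor}, and an
infinite $c$ with the following property. Each piece $P$ of $\cP$ either is a
piece of $\cP'$ with the same rank, or has infinite rank and an internal
factorization $P=B_1\cdots B_m$ into \emph{blocks} such that:
\begin{enumerate}[label=(H.\arabic*)]
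\item\label{H1} each block is a union of pieces of $\cP'$;
\item\label{H2} $T^{\nu(P)}(I)\subseteq T^c_{\cP'}(I)$ for every interval $I$
  contained in a block;
\item\label{H3} the sequence $T^c_{\cP'}(B_1),\dots,T^c_{\cP'}(B_m)$ is
  smooth.
\end{enumerate}
Heights are always standard.
\end{definition}

\begin{lemma}\label{lem:approx}
For every interval $U$ of $u$, there is a ranked partition $\cP$ of some
height such that $T(U)\subseteq T_\cP(U)$.
\end{lemma}

\begin{proof}
Let $H$ be the size of the semigroup in which $T$ takes its values. Put
$\nu_h=h(c+3^H)$, where, using~\ref{U1}, we choose an infinite $c$ such that
$T^{\nu_{H+1}}(U)=T(U)$.

For $h=0,\dots,H$ we construct a ranked partition $\cP_h$ of height $h$ with
all ranks at most $\nu_h$, together with an internal factorization of $U$ into
intervals called \emph{$h$-blocks}. Each $h$-block $B$ will be a union of at
most $3^h$ pieces of $\cP_h$. Its \emph{value} $T^c_{\cP_h}(B)$ will have depth
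at least $h$, unless $B$ is the last $h$-block. By~\eqref{eq:submult}, the
bounds on the ranks and on the number of pieces imply that
\begin{equation}\label{eq:block}
  T^{\nu_{h+1}}(I)\subseteq T^c_{\cP_h}(I)
  \qquad\text{for every interval $I$ contained in an $h$-block.}
\end{equation}

The pieces of $\cP_0$ are the single positions of $u$, with rank $0$, and the
$0$-blocks are the single positions of $U$. To pass from $h$ to $h+1$, set the
last $h$-block aside. Divide the other $h$-blocks into groups from left to
right, closing a group as soon as the product of its values has depth greater
than $h$. One unfinished group may remain.

Consider a closed group $B_1,\dots,B_m$ with values $S_1,\dots,S_m$. Its union
becomes an $(h+1)$-block. If $m\le2$, we keep its pieces, and its value has
depth greater than $h$. If $m\ge3$, then $S_1,\dots,S_{m-1}$ is smooth of depth
$h$, since its terms have depth at least $h$ and its product has depth at most
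$h$. We merge $B_1\cdots B_{m-2}$ into one piece of rank $\nu_{h+1}$ and keep
the pieces of $B_{m-1}$ and $B_m$. The value of the new block has
$S_{m-1}S_m$ as a factor, so its depth is greater than $h$ by
Lemma~\ref{lem:smooth}\ref{sm:b}.

If there is an unfinished group, its values also form a smooth sequence, and
we merge it into one piece of rank $\nu_{h+1}$. This piece, if present, and
the block set aside form the last $(h+1)$-block. All other pieces are kept.

The construction is internal, and each new block has at most
$2\cdot3^h+1\le3^{h+1}$ pieces. The merged pieces satisfy~\ref{H1}
and~\ref{H3} by construction and~\ref{H2} by~\eqref{eq:block}. So $\cP_{h+1}$
has height $h+1$.

No element has depth $H$ or more, so $U$ is a single $H$-block.
By~\eqref{eq:block},
\[
  T(U)=T^{\nu_{H+1}}(U)\subseteq T^c_{\cP_H}(U)\subseteq T_{\cP_H}(U).
  \qedhere
\]
\end{proof}

The next lemma raises the height by one on intervals lying inside a piece.
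It preserves an arbitrary second valuation $\Gamma$, which will carry all the
other requirements.

\begin{lemma}\label{lem:step}
Let $T=T_k\tau$ be a valuation of $u$, where $\tau$ is $(k-1)$-robust. Let
$\cP$ have height $h+1$ and predecessor $\cP'$. Let $\Gamma$ be a valuation of
$u$ such that $\sigma=T_{\cP'}\times\Gamma$ is $(k-1)$-robust. Then
$(T_\cP\times\Gamma)(I)$ is realized for every interval $I$ contained in a
piece of $\cP$.
\end{lemma}

\begin{proof}
Call $I$ \emph{good} if $(T_\cP\times\Gamma)(I)$ is realized.
By~\eqref{eq:submult}, a product of a standard number of good intervals is
good. Fix a piece $P$ of $\cP$. If it is a piece of $\cP'$ with the same rank,
then $T_\cP$ and $T_{\cP'}$ agree on its subintervals, which are therefore
good.

Otherwise, let $c$ and $P=B_1\cdots B_m$ be as in
Definition~\ref{def:height}, and put $\nu=\nu(P)$ and
$S_l=T^c_{\cP'}(B_l)$. An interval $I$ contained in a block is good, because
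$\sigma$ is realizable and
\[
  T_\cP(I)\subseteq T^\nu(I)\subseteq T^c_{\cP'}(I)\subseteq T_{\cP'}(I).
\]
Removing at most two such intervals from a subinterval of $P$ leaves a union
of consecutive blocks, or nothing. So it remains to treat these unions.

By~\ref{U2} and Lemma~\ref{lem:pairs}, there is a standard $r$ such that
$\sigma^r(I)$ is realized for all $I$, and such that the conclusion of
Lemma~\ref{lem:pairs} holds for $\tau$ and $\sigma$ at level $k-1$. Choose a
standard $e\ge3$ such that all $e$th powers in the typing of $\sigma$ are
idempotent. Give each union $V=B_i\cdots B_j$ the colour
\[
  (E,g)=\bigl(S_i\cdots S_j,\ \Gamma^{r+2}(V)\bigr).
\]
This colouring is internal. By Lemma~\ref{lem:ramsey}, applied to the chain
of blocks, it suffices to show that every $e$-repetitive $V$ is good.

For such a $V$, the element $E=E^e$ is idempotent, and $\Gamma(V)\le g^e$
by~\eqref{eq:submult}. Since $V$ has at least three blocks, we may write
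$V=B_iMB_j$. By~\eqref{eq:submult} and~\ref{H2},
\begin{equation}\label{eq:demand}
  T_\cP(V)\subseteq T^{\nu+2}(V)\subseteq S_i\,T^\nu(M)\,S_j
  =\bigcup_{s\in T^\nu(M)}F_s,
  \qquad\text{where }F_s=S_i\,(\dn s)\,S_j .
\end{equation}
If $T^\nu(M)$ is empty, then so is $T_\cP(V)$, and a random word realizing
$\sigma(V)$ shows that $V$ is good. Assume that it is not empty. By~\ref{H3}
and Lemma~\ref{lem:smooth}\ref{sm:a},
\begin{equation}\label{eq:absorb}
  EF_s=F_s=F_sE .
\end{equation}

\smallskip\noindent
{\bf Claim.} For each $s\in T^\nu(M)$, the type $(E\cup F_s,\,g^e)$ is
realized.

\smallskip
There is an interval $J$ with $M\le_k^\nu J$ and $s\le\tau^\nu(J)$. As $\nu$ is
infinite, we have $s\le\tau^r(J)$ and, by~\ref{O3}, $J\le_{k-1}^rM$. The choice
of $r$ therefore gives random words
\[
  Y\preceq_{k-1}Z\qquad\text{with}\qquad
  Y\models s\quad\text{and}\quad Z\models\sigma^r(M).
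\]
Choose also $Z'\models\sigma^r(B_i)$ and $Z''\models\sigma^r(B_j)$, and put
$X=Z'ZZ''$. By~\ref{H1} we have $T^c_{\cP'}(M)=S_{i+1}\cdots S_{j-1}$. Since
$r<c$, the random words $Z'$, $Z$ and $Z''$ thus have the types $S_i$,
$S_{i+1}\cdots S_{j-1}$ and $S_j$ in the first component. In the second
component, $g\le\Gamma^r(B_i)\Gamma^r(M)\Gamma^r(B_j)$. Hence $X\models(E,g)$.

Every element of $F_s$ lies below some $s'ss''$ with $s'\in S_i$ and
$s''\in S_j$. Since $Z'\models S_i$ and $Z''\models S_j$, there are
$Y'\models s'$ and $Y''\models s''$ with $Z'\preceq_kY'$ and
$Z''\preceq_kY''$. By~\eqref{eq:reverse} and Lemma~\ref{lem:hybrid},
\[
  Y'YY''\preceq_{k-1}X,\qquad\text{while}\qquad Y'YY''\models s'ss''.
\]
So Proposition~\ref{prop:power} applies to $X$, $E$ and $F_s$. Together
with~\eqref{eq:absorb}, it shows that $X^{e\lceil n^\eps\rceil}$ has type
$E\cup F_s$ for small $\eps$. As $g^e$ is idempotent, \ref{T2} shows that this
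power also has type $g^e$ for small $\eps$. This proves the claim.

\smallskip
Multiply the types in the claim, in any order. The product is realized and
its second component is $g^e$. By~\eqref{eq:absorb}, its first component
contains every $F_s$. By~\eqref{eq:demand}, it lies above
$(T_\cP\times\Gamma)(V)$, so $V$ is good.
\end{proof}

We call $(T_k\tau)_\cP$ an \emph{approximant of index $(k,h)$} if $\tau$ is
$(k-1)$-robust and $\cP$ has height $h$ relative to $T_k\tau$.

\begin{lemma}\label{lem:glue}
Let $\Theta=\gamma\times\theta_1\times\dots\times\theta_p$, where $\gamma$ is a
homomorphism and the $\theta_i$ are approximants on $u$ with ranked partitions
$\cP_i$. If $\Theta(I)$ is realized whenever $I$ is contained in a piece of
some $\cP_i$, then $\Theta$ is realizable.
\end{lemma}

\begin{proof}
Call an interval \emph{small} if it is a single position or is contained in a
piece of some $\cP_i$. This is an internal condition, and $\Theta(I)$ is
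realized for every small $I$. By~\ref{U2}, there is a standard $r$ such that
$\Theta^r(I)$ is realized for every small $I$.

Factor an arbitrary interval internally as $I=I_1\cdots I_m$, each time
taking the longest small prefix of what remains. If $I_l$ starts inside a
piece $P$ of $\cP_i$, then it contains the rest of $I\cap P$. Hence each piece
meets at most two of the $I_l$. Applying~\ref{V1} or~\ref{V2} once in each
piece of each partition gives
\[
  \Theta(I)\le\Theta^{r+1}(I)\le\Theta^r(I_1)\cdots\Theta^r(I_m).
\]
The right-hand side is realized by~\ref{U3}.
\end{proof}

These three lemmas combine into the main result of the section.

\begin{theorem}\label{thm:robust}
Let $\gamma$ be a homomorphism to a finite semigroup and let $p\in\N$. For
$i=1,\dots,p$, let $k_i\ge1$ and let $\tau_i$ be a $(k_i-1)$-robust valuation.
Then, on every pseudofinite word, the valuation
\begin{equation}\label{eq:product}
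  \gamma\times T_{k_1}\tau_1\times\dots\times T_{k_p}\tau_p
\end{equation}
is $k$-robust for every $k$.
\end{theorem}

\begin{proof}
We first show that every product
$\Theta=\gamma\times\theta_1\times\dots\times\theta_p$ of a homomorphism and
finitely many approximants is realizable. Order the indices $(k,h)\in\N^2$
lexicographically. We use induction on the finite multiset of indices of the
$\theta_i$, where a multiset decreases when one element is replaced by
finitely many smaller ones. This order is well founded~\cite{DM}.

By Lemma~\ref{lem:glue}, which also settles the case $p=0$, we need only
consider an interval $I$ inside a piece of the partition of some $\theta_i$.
Let $(k,h)$ be the index of $\theta_i$. If $h=0$, then $I$ is a single
position, and its letter realizes $\Theta(I)$. If $h>0$, let $\sigma$ be
obtained from $\Theta$ by replacing the partition of $\theta_i$ with its
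predecessor. By Lemma~\ref{lem:step}, with $\Gamma$ the product of the other
factors, it suffices to show that $\sigma$ is $(k-1)$-robust.

So let $\gamma'$ be a homomorphism and, for $j=1,\dots,q$, let
$1\le l_j\le k-1$ and let $\rho_j$ be $(l_j-1)$-robust. Given an interval $U$,
we must realize
\begin{equation}\label{eq:test}
  (\sigma\times\gamma'\times T_{l_1}\rho_1\times\dots\times
  T_{l_q}\rho_q)(U).
\end{equation}
Lemma~\ref{lem:approx} gives approximants $\psi_j$, of some indices
$(l_j,h_j)$, with $(T_{l_j}\rho_j)(U)\subseteq\psi_j(U)$. Viewing
$\gamma\times\gamma'$ as one homomorphism, the valuation
$\sigma\times\gamma'\times\psi_1\times\dots\times\psi_q$ is again a product of
a homomorphism and approximants. Its multiset of indices is obtained from
that of $\Theta$ by replacing $(k,h)$ with
\[
  (k,h-1),\ (l_1,h_1),\ \dots,\ (l_q,h_q),
\]
all of which are smaller than $(k,h)$. By induction it is realizable. Its
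value at $U$ lies above~\eqref{eq:test}, which is therefore realized. This
completes the induction.

By Lemma~\ref{lem:approx} again, each value of~\eqref{eq:product} lies below
a value of a product of $\gamma$ and approximants. Hence every valuation of
the form~\eqref{eq:product} is realizable. Adding the factors allowed in the
definition of $k$-robustness gives another valuation of this form, and the
theorem follows.
\end{proof}

\begin{corollary}\label{cor:chains}
Let $\alpha$ be a homomorphism from $A^+$ to a finite semigroup, let $k,m\ge1$
be standard, and let $u_1\le_k\dots\le_ku_m$ be pseudofinite words. Then there
are random words $X_1\preceq_k\dots\preceq_kX_m$ such that, for large $n$,
every word in the support of $X_i(n)$ has image $\alpha(u_i)$ under $\alpha$.
\end{corollary}

\begin{proof}
Define valuations $\tau_i$ of $u_i$ by $\tau_m=\alpha$ and
$\tau_i=\alpha\times T_k\tau_{i+1}$ for $i<m$. By Theorem~\ref{thm:robust} and
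downward induction, they are all $k$-robust. We write $u_i$ also for the
interval of all positions of $u_i$. Since $u_i\le_ku_{i+1}$, we have
$\tau_{i+1}(u_{i+1})\in(T_k\tau_{i+1})(u_i)$. So for any
$X_i\models\tau_i(u_i)$ there is $X_{i+1}\models\tau_{i+1}(u_{i+1})$ with
$X_i\preceq_kX_{i+1}$. Starting from a random word $X_1$ realizing
$\tau_1(u_1)$, we obtain the required chain.
\end{proof}

\section{An application to the alternation hierarchy}\label{sec:application}

By Lemma~\ref{lem:chain}, the absence of a difference chain with regular
predicates is witnessed by alternating chains of words.
Corollary~\ref{cor:chains} turns these into an alternating chain of random
words, which rules out difference chains of circuits.

\begin{theorem}\label{thm:gap}
Let $k,m\ge1$, let $\Lambda$ be $\Sigma$ or $\Pi$, and let $L_1$ and $L_0$ be
disjoint regular languages. Exactly one of the following holds.
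\begin{enumerate}
\item\label{gap:a} Some language in $\diff_m(\Lambda_k[\reg])$ separates
  $L_1$ from $L_0$.
\item\label{gap:b} There is $\delta>0$ such that, for infinitely many $N$, no
  set in $\diff_m(\Lambda_k\br{N^\delta})$ separates $L_1\cap A^N$ from
  $L_0\cap A^N$.
\end{enumerate}
In particular, if some language in $\diff_m(\Lambda_k[\cN])$ separates $L_1$
from $L_0$, then so does some language in $\diff_m(\Lambda_k[\reg])$.
\end{theorem}

\begin{proof}
By~\eqref{eq:logic-circuit}, a separator in $\diff_m(\Lambda_k[\cN])$
excludes~\ref{gap:b}. So both assertions follow once we show that the failure
of~\ref{gap:a} implies~\ref{gap:b}.

Suppose~\ref{gap:a} fails. For each $r\in\N$, apply Lemma~\ref{lem:chain} to
$D_k^r$ if $\Lambda=\Sigma$, and to the lattice of complements of members of
$D_k^r$ if $\Lambda=\Pi$. As $r$ varies, the resulting chains define
pseudofinite words $u_1,\dots,u_{m+1}$, with $u_i$ in the ultrapower of
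$L_{i\bmod2}$. They satisfy $u_i\le_ku_{i+1}$ for all $i$ in the first case,
and $u_{i+1}\le_ku_i$ for all $i$ in the second.

Apply Corollary~\ref{cor:chains}, with a homomorphism recognizing both $L_0$
and $L_1$, to this chain or to its reverse. We obtain random words
$X_1,\dots,X_{m+1}$ such that, for large $n$, the $X_i(n)$ have a common
length $N=N(n)$ and $X_i(n)$ is supported in $L_{i\bmod2}$. Let $\eta$ be a
common margin. Taking complements when $\Lambda=\Pi$, we have in both cases
\begin{equation}\label{eq:final}
  \Pr[X_{i+1}(n)\in C]\ge\Pr[X_i(n)\in C]-n^{-\eta}
  \qquad\text{for all }C\in\Lambda_k\br{n^\eta}.
\end{equation}

Fix a large $n$. Suppose that sets $K_1\supseteq\dots\supseteq K_m$ in
$\Lambda_k\br{n^\eta}$ give a difference chain separating $L_1\cap A^N$ from
$L_0\cap A^N$, and put $K_{m+1}=\emptyset$. Then $\Pr[X_1(n)\in K_1]=1$. The
set $K_i-K_{i+1}$ is disjoint from $L_{(i+1)\bmod2}$, so~\eqref{eq:final}
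gives
\[
  \Pr[X_{i+1}(n)\in K_{i+1}]=\Pr[X_{i+1}(n)\in K_i]
  \ge\Pr[X_i(n)\in K_i]-n^{-\eta}
\]
for $i=1,\dots,m$. Hence $0\ge1-mn^{-\eta}$, which is false for large $n$.

Thus, for large $n$, there is no separator in
$\diff_m(\Lambda_k\br{n^\eta})$ at length $N(n)$. This forces $N(n)>n^\eta$,
since otherwise $L_1\cap A^N$ would be a separator in $\Sigma_0\br{n^\eta}$.
So the lengths $N(n)$ are unbounded. Finally, $N(n)\le n^b$ for some constant
$b>0$ and all large $n$, and~\ref{gap:b} holds with $\delta=\eta/b$.
\end{proof}

Every subset of $A^N$ lies in $\Sigma_0\br N$, so the bound in~\ref{gap:b} is
optimal up to the value of $\delta$. Separating a language from its
complement, we obtain the equalities announced in the introduction.

\begin{corollary}\label{cor:final}
For all $k,m\ge1$ and $\Lambda\in\{\Sigma,\Pi\}$,
\[
  \diff_m(\Lambda_k[\cN])\cap\reg=\diff_m(\Lambda_k[\reg]).
\]
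Consequently, for every $k\ge1$,
\[
  \Sigma_k[\cN]\cap\reg=\Sigma_k[\reg],\qquad
  \Pi_k[\cN]\cap\reg=\Pi_k[\reg],\qquad
  \cB\Pi_k[\cN]\cap\reg=\cB\Pi_k[\reg].
\]
\end{corollary}

\begin{proof}
The inclusion from right to left holds because sentences with regular
predicates define regular languages. For the converse, apply
Theorem~\ref{thm:gap} to a regular language $L$ and its complement, whose
only separator is $L$. The case $m=1$ gives the equalities for $\Sigma_k$ and
$\Pi_k$, and the union over all $m$ gives the one for $\cB\Pi_k$.
\end{proof}

\end{document}
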